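\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}

\title[Uniqueness and the critical dimensions]{Uniqueness of radial solutions for subcritical $m$-Laplacian equations and the critical dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study positive radial solutions of $-\Delta_m u=f(u)$ in a ball of $\R^N$ with zero boundary data. When $N\ge m^2$, we prove that there is at most one such solution for \emph{every} positive nonlinearity that is superlinear and at most critical,
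\[
(m-1)f(u)<uf'(u)\le (m^*-1)f(u),\qquad m^*=\frac{Nm}{N-m}.
\]
Neither the monotonicity of $uf'/f$ nor any condition on $F/f$ is needed. The statement is false whenever $m<N<m^2$. For $2\le N<m^2$, which includes all dimensions $2\le N\le m$, it holds with an explicit exponent in place of $m^*-1$.

For $-\Delta u=\lambda u^q+u^p$ with $1\le q<p\le 2^*-1$, uniqueness in the full range of exponents was proved by Erbe and Tang for $N\ge6$. We settle the cases $N=4,5$. For $N=3$ we prove uniqueness whenever $p-q\le2$, and the constant $2$ cannot be increased. In particular, $-\Delta u=\lambda u^3+u^5$ has exactly one positive solution in the unit ball of $\R^3$ if $\lambda>8/(\sqrt3\,\pi)$, and none for the other $\lambda>0$. This confirms a picture proposed by Brezis and Nirenberg in 1983 on numerical grounds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $m>1$ and $N\ge2$, and let $B_R\subset\R^N$ be the ball of finite radius $R$ about the origin. This paper is concerned with radial solutions $u\in C^1(\overline{B_R})$ of
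\begin{equation}\label{eq:P}
\begin{cases}
-\Delta_m u=f(u),\quad u>0&\text{in }B_R,\\
u=0&\text{on }\partial B_R,
\end{cases}
\end{equation}
where $\Delta_mu=\operatorname{div}(|\nabla u|^{m-2}\nabla u)$. We write $m'=m/(m-1)$, $F(u)=\int_0^uf$, and $m^*=Nm/(N-m)$ when $N>m$. As in \cite{PZZ}, we call
\[
g(u)=\frac{uf'(u)}{f(u)}
\]
the order function of $f$. Our standing assumptions are the following.
{\it\begin{enumerate}[label=$\mathbf{(H_{\arabic*})}$]
\item\label{H1} $f\in C[0,\infty)\cap C^1(0,\infty)$, and $f>0$ on $(0,\infty)$;
\item\label{H2} $f(u)/u^{m-1}$ is strictly increasing on $(0,\infty)$.
\end{enumerate}}

The two best known uniqueness criteria for radial solutions of $m$-Laplacian equations both restrict the shape of $f$. The first asks that $g$ be non-increasing where $f>0$. Under this hypothesis Serrin and Tang \cite{SeT} proved the uniqueness of ground states for $N>m$, and Pucci, Zhang and Zhong \cite{PZZ} recently treated the dimensions $N\le m$. The second criterion is
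\begin{equation}\label{eq:ET}
\Big(\frac Ff\Big)'\ge\frac{N-m}{Nm}.
\end{equation}
It was used by Erbe and Tang \cite{ET} for \eqref{eq:P} and by Pucci and Serrin \cite{PS98} for ground states. Both criteria can fail for a sum of two positive powers.

It is natural to ask whether a condition on the shape of $f$ is needed at all, or whether it suffices that $f$ be superlinear and subcritical. For $m=2$ and $N\ge3$, Ni and Nussbaum \cite{NN} proved in 1985 that \eqref{eq:P} has at most one solution if
\begin{equation}\label{eq:NN}
1<g(u)\le\frac N{N-2}.
\end{equation}
They also showed that uniqueness can fail for supercritical growth. We shall see that $N/(N-2)$ can be replaced by the critical exponent $(N+2)/(N-2)$ exactly when $N\ge4$.

To cover all dimensions at once, put
\begin{equation}\label{eq:pbar}
\omega_1=\frac{m(N-1)}{m^2-1},\qquad \omega_*=\Big(\frac{\omega_1^{m+1}}m\Big)^{1/m},\qquad \bar p=\frac{m'N}{\omega_*}-1 ,
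\end{equation}
and consider the following condition.
{\it\begin{enumerate}[label=$\mathbf{(H_{3})}$]
\item\label{H3} If $N\ge m^2$, there is $\zeta\in[0,\infty]$ such that $g\ge m^*-1$ on $(0,\zeta)$ and $g\le m^*-1$ on $(\zeta,\infty)$. If $N<m^2$, then $g\le\bar p$ on $(0,\infty)$.
\end{enumerate}}
Our main results are the next two theorems.

\begin{theorem}\label{th:main}
Let $m>1$ and $N\ge2$, and assume \ref{H1}--\ref{H3}. Then \eqref{eq:P} has at most one radial solution. In particular, this is so if $N\ge m^2$, \ref{H1} holds and $m-1<g\le m^*-1$.
\end{theorem}

\begin{theorem}\label{th:sharp}
Let $m<N<m^2$ and $p=m^*-1$. Choose $q$ in the non-empty range
\[
\frac{N(m-1)}{N-m}<q+1<m^*-m'.
\]
Then $f(u)=u^q+u^p$ satisfies $m-1<g<m^*-1$, and \eqref{eq:P} has at least two radial solutions for every large $R$.
\end{theorem}

Thus, for $N>m$, \emph{uniqueness holds throughout the class $m-1<g\le m^*-1$ if and only if $N\ge m^2$}. The exceptional dimensions $m<N<m^2$ are the critical dimensions, in the sense of Pucci and Serrin \cite{PS90}, of the Brezis--Nirenberg existence problem for $\Delta_m$; see \cite{Eg}. For $m=2$, Theorem~\ref{th:sharp} is due to Atkinson and Peletier \cite{AP}, and our short proof follows their approach and that of Knaap and Peletier \cite{KP}. The new assertion is Theorem~\ref{th:main}.

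\begin{remark}
For $N\ge m^2$, condition \ref{H3} holds if $g$ is non-increasing, and it holds if $g\le m^*-1$. It only asks that $g$ cross the single level $m^*-1$ at most once, and downwards. Otherwise $g$ may oscillate freely.

The exponent $\bar p$ equals $m^*-1$ at $N=m^2$. For $m=2$ we have
\[
\bar p=\tfrac94\sqrt6-1>\tfrac92\quad(N=3),\qquad \bar p=6\sqrt3-1>9\quad(N=2).
\]
For comparison, \eqref{eq:NN} requires $g\le3$ when $N=3$.
\end{remark}

When $m=2$ and $f\in C^1[0,\infty)$, all solutions of \eqref{eq:P} are radial \cite{GNN}, and we obtain more.

\begin{corollary}\label{cor}
Let $m=2$, and let $f\in C^1[0,\infty)$ satisfy \ref{H1} and \ref{H3}.
\begin{itemize}
\item[(i)] For every solution $u$ of \eqref{eq:P}, the second Dirichlet eigenvalue of $-\Delta-f'(u)$ in $B_R$ is positive.
\item[(ii)] If \ref{H2} holds, there is at most one solution. It is non-degenerate and has Morse index one.
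\item[(iii)] If $f\in C^2[0,\infty)$ is convex and $f(0)>0$, there are at most two solutions.
\end{itemize}
\end{corollary}

The guiding example is
\begin{equation}\label{eq:two}
-\Delta u=\lambda u^q+u^p,\quad u>0\ \text{ in }B_R,\qquad u=0\ \text{ on }\partial B_R,
\end{equation}
where $N\ge3$, $\lambda>0$ and $1\le q<p\le\frac{N+2}{N-2}$. Here $g$ is increasing. The uniqueness question for \eqref{eq:two} goes back to Brezis and Nirenberg \cite{BN} and to Ni and Nussbaum \cite{NN}. The case $q=1$ was settled in \cite{KL,Zh,Sr}; see \cite{AY} for the $m$-Laplacian. Erbe and Tang \cite{ET} obtained the full range of exponents for $N\ge6$, and partial ranges for $3\le N\le5$; see also \cite{OS}. The obstruction in low dimensions is that \eqref{eq:ET} fails when $p$ is critical and $p-q>1$. To our knowledge the problem has since remained open for $N=3,4,5$.

For $N=3$ and $p=5$, Brezis and Nirenberg \cite{BN} reported numerical computations that suggest two solutions for large $\lambda$ when $1<q<3$. The existence of two solutions was proved in \cite{AP}. For $q=3$ the computations suggest a threshold $\lambda_0$, with exactly one solution for $\lambda>\lambda_0$ and none for $\lambda\le\lambda_0$.

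\begin{theorem}\label{th:two}
Let $N\ge3$, $\lambda>0$ and $1\le q<p\le\frac{N+2}{N-2}$. If $N=3$, assume also that $p-q\le2$.
\begin{itemize}
\item[(i)] Problem \eqref{eq:two} has at most one solution. It is non-degenerate and has Morse index one.
\item[(ii)] If $N=3$, $q=3$ and $p=5$, a solution exists if and only if $\lambda R>8/(\sqrt3\,\pi)$.
\end{itemize}
\end{theorem}

By Theorem~\ref{th:sharp}, the bound $p-q\le2$ cannot be replaced by a larger constant.

We use the shooting method of Coffman \cite{Co} and Kwong \cite{Kw}, the inversion method of Peletier and Serrin \cite{PeS}, and the Pohozaev function of \cite{SeT,PZZ}. The proof of Theorem~\ref{th:main} rests on two new observations. First, the variation of the Pohozaev function gives a lower bound for $-ru'/u$ at the first critical point of the variation of $\log r(u)$. Second, from that point on an identity that does not involve $f'$ takes over, and the two estimates match when $N\ge m^2$. The three-dimensional part of Theorem~\ref{th:two} needs a different idea. At a degenerate solution, the quotient of the kernel element by $u$ is a convex function of $-ru'/u$, and this turns the problem into inequalities between moments of $u$.

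\begin{remark}
We treat only positive nonlinearities, so our theorems do not cover the free boundary problem of \cite{SeT,PZZ}, in which $f\le0$ near the origin. We do not claim that $\bar p$ is optimal for $N<m^2$, and we do not determine the exact number of solutions of \eqref{eq:two} for $N=3$, $p=5$, $1<q<3$. For recent progress on sign-changing solutions, see Tang \cite{Ta} and \cite{CW,GJL}.
\end{remark}

\section{Radial solutions: dependence on the height}

In this section and the next we assume only \ref{H1}, unless stated otherwise. Set
\[
n=\frac{N-m}{m-1}.
\]
Then $n+1>0$, $N+n=m(n+1)$ and $\omega_1=\frac{m(n+1)}{m+1}$. Moreover, $m^*=m'N/n$ if $N>m$, and
\begin{equation}\label{eq:dim}
N\ge m^2\iff n\ge m\iff n\ge\omega_1 .
\end{equation}

A radial solution of \eqref{eq:P} solves, for some $\alpha>0$,
\begin{equation}\label{eq:ivp}
(r^{N-1}|u'|^{m-2}u')'=-r^{N-1}f(u),\qquad u(0)=\alpha,\quad u'(0)=0 .
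\end{equation}
Let $[0,R(\alpha))$ be the maximal interval on which the solution of \eqref{eq:ivp} is positive, and let $\mathcal C=\{\alpha>0:R(\alpha)<\infty\}$. When $\alpha$ is fixed we write $R$ for $R(\alpha)$. On $(0,R)$ we have $u'<0$, and we define
\[
W=r^{N-1}|u'|^{m-1}=\int_0^rf(u)\rho^{N-1}\dd\rho,\qquad y=-ru',\qquad \omega=\frac yu,\qquad \kappa=\frac{r^Nf(u)}W .
\]
These four functions are positive. \emph{A dot always denotes the derivative $r\,\mathrm d/\mathrm dr$.} Since $y=r^{-n}W^{1/(m-1)}$, we get
\begin{equation}\label{eq:sys}
\dot u=-y,\qquad \dot W=\kappa W,\qquad \dot y=\Big(\frac\kappa{m-1}-n\Big)y,\qquad \dot\omega=\omega\Big(\omega-n+\frac\kappa{m-1}\Big).
\end{equation}

\begin{proposition}\label{prop:ivp}
Problem \eqref{eq:ivp} has a unique solution, and $u$ and $W$ are of class $C^1$ in $\alpha$ as long as $u>0$. The function $\phi=\partial_\alpha u$ is continuous on $[0,R)$, with $\phi(0)=1$, and
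\begin{equation}\label{eq:lin}
\partial_\alpha W=\int_0^rf'(u)\phi\,\rho^{N-1}\dd\rho,\qquad (m-1)W\phi'=u'\,\partial_\alpha W .
\end{equation}
As $r\to0$ we have $\kappa\to N$ and $r^{-m'}y\to(f(\alpha)/N)^{1/(m-1)}$.
\end{proposition}

\begin{proof}
Near $r=0$ the problem is equivalent to
\[
u(r)=\alpha-\int_0^r\Big(\rho\int_0^1s^{N-1}f(u(s\rho))\dd s\Big)^{1/(m-1)}\dd\rho .
\]
Because $f(\alpha)>0$, the right side is a $C^1$ function of $(\alpha,u)\in\R\times C[0,\varepsilon]$ for $u$ near the constant $\alpha$. Its derivative in $u$ has norm $O(\varepsilon^{m'})$, so the contraction principle with a parameter applies. For $r\ge\varepsilon$ we use the system $u'=-(r^{1-N}W)^{1/(m-1)}$, $W'=r^{N-1}f(u)$, which is of class $C^1$ for $u,W>0$. Differentiation in $\alpha$ gives \eqref{eq:lin}, and the two limits follow from the integral formula for $W$.
\end{proof}

\begin{proposition}\label{prop:omega}
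If $\omega(r_0)\ge n$ for some $r_0\in(0,R)$, then $R<\infty$, and $\omega$ increases strictly to $\infty$ on $[r_0,R)$.
\end{proposition}

\begin{proof}
By \eqref{eq:sys}, $\dot\omega>\omega(\omega-n)$. Hence $\omega$ is strictly increasing after $r_0$, and it cannot remain finite for all $r>r_0$. So $R<\infty$, and $\omega\to\infty$ at $R$ because $u(R)=0<y(R)$.
\end{proof}

\section{The inverse problem and its linearization}

We now take the level $t=u\in(0,\alpha)$ as the independent variable. Then
\begin{equation}\label{eq:inv}
\frac{\mathrm d\log r}{\mathrm dt}=-\frac1y,\qquad \frac{\mathrm d\log W}{\mathrm dt}=-\frac\kappa y,
\end{equation}
with $y=r^{-n}W^{1/(m-1)}$ and $\kappa=r^Nf(t)/W$. The right sides are continuous in $t\ge0$ and smooth in $r,W>0$. If $\alpha\in\mathcal C$, the solution extends to $t=0$. It follows that $\mathcal C$ is open, and that $(r,W)$ is of class $C^1$ in $(t,\alpha)$ up to $t=0$. In particular, $R\in C^1(\mathcal C)$.

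Let $\delta$ denote the derivative in $\alpha$ \emph{at fixed level $t$}. For $\alpha\in\mathcal C$, put
\[
a=\delta\log r,\qquad b=\frac{\delta\log W}{m-1}.
\]
We regard $a$ and $b$ as functions of $r\in(0,R]$.

\begin{proposition}\label{prop:ab}
We have $R'(\alpha)=R\,a(R)$ and
\begin{gather}
\phi=ya,\qquad \partial_\alpha W=W\big((m-1)b-\kappa a\big),\label{eq:phia}\\
\dot a=na-b,\qquad \dot b=m'\kappa\big((n+1)a-b\big).\label{eq:ab}
\end{gather}
As $r\to0$, $r^{m'}a$ has a positive finite limit and $b/a\to n+m'$.
\end{proposition}

\begin{proof}
The formula for $R'$ is the definition of $a$ at $t=0$, and \eqref{eq:phia} is the chain rule. Next, $\delta\log y=b-na$ and $\delta\log\kappa=Na-(m-1)b$. Applying $\delta$ to \eqref{eq:inv} and multiplying by $-y$, we find
\[
\dot a=na-b,\qquad (m-1)\dot b=\kappa\big((N+n)a-mb\big),
\]
which is \eqref{eq:ab}. The limits follow from \eqref{eq:phia} and Proposition~\ref{prop:ivp}, since $\partial_\alpha W=O(W)$ and $N/(m-1)=n+m'$.
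\end{proof}

In particular, $\phi$ extends continuously to $[0,R]$, and it has the sign of $a$.

\begin{proposition}\label{prop:zero}
For $\alpha\in\mathcal C$, the function $Z=u\,\partial_\alpha W-(m-1)W\phi$ satisfies
\begin{equation}\label{eq:Z}
Z(r)=\int_0^r\big(uf'(u)-(m-1)f(u)\big)\phi\,\rho^{N-1}\dd\rho,\qquad Z(R)=-(m-1)W(R)\phi(R).
\end{equation}
If \ref{H2} holds, $\phi$ has a zero in $(0,R)$.
\end{proposition}

\begin{proof}
The first formula follows from \eqref{eq:lin}. The second holds because $\partial_\alpha W$ is bounded near $R$, by \eqref{eq:phia}. If \ref{H2} holds and $\phi>0$ on $[0,R)$, the first formula gives $Z(R)>0$ while the second gives $Z(R)\le0$.
\end{proof}

\begin{proposition}\label{prop:red}
If $\phi(R(\alpha))<0$ for every $\alpha\in\mathcal C$, then $\mathcal C$ is empty or a half-line, and $R(\alpha)$ is strictly decreasing on $\mathcal C$. Hence \eqref{eq:P} has at most one radial solution in each ball.
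\end{proposition}

\begin{proof}
We have $R'<0$ on $\mathcal C$. Suppose that a component of $\mathcal C$ has a finite right endpoint $\bar\alpha$. The solution of height $\bar\alpha$ is positive on $[0,\infty)$, so continuous dependence gives $R(\alpha)\to\infty$ as $\alpha\uparrow\bar\alpha$. This contradicts $R'<0$. Thus every component is unbounded, and there is at most one.
\end{proof}

\section{Proof of Theorem \ref{th:main}}

The theorem is a consequence of the following oscillation result, in which \ref{H2} is not needed.

\begin{proposition}\label{prop:osc}
Assume \ref{H1} and \ref{H3}, and let $\alpha\in\mathcal C$. Then $\phi$ has at most one zero in $(0,R]$. If it vanishes at some $r_1<R$, then $\phi<0$ on $(r_1,R]$.
\end{proposition}

By Proposition~\ref{prop:ab}, $a>0$ and $\dot a<0$ near $r=0$. If $\dot a<0$ on all of $(0,R)$, there is nothing to prove. We therefore assume that $\dot a$ has a first zero $r_0\in(0,R)$. It suffices to show that
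\begin{equation}\label{eq:goal}
a<0\quad\text{on }[r_0,R].
\end{equation}

\subsection{Two auxiliary functions: $P$ and $\Phi$}
For $\nu>0$, the Pohozaev function of \cite{SeT,PZZ} is, in our notation and up to a constant factor,
\begin{equation}\label{eq:Poh}
P=Wy-\nu Wu+\frac\nu Nr^Nuf(u)=Wu\Big(\omega-\nu+\frac\nu N\kappa\Big).
\end{equation}
It vanishes at $r=0$, and \eqref{eq:sys} gives
\begin{equation}\label{eq:Pdot}
\dot P=(\nu-n)Wy+r^Ny\,\Gamma(u),\qquad \Gamma(t)=f(t)\Big(m'-\frac\nu N\big(1+g(t)\big)\Big).
\end{equation}
Throughout this section we take
\[
\nu=n\quad\text{if }N\ge m^2,\qquad \nu=\omega_*\quad\text{if }N<m^2 .
\]
Observe that
\begin{equation}\label{eq:max}
\omega_*^m=\max_{s\ge0}\,s^m(n+1-s),
\end{equation}
and that the maximum is attained only at $s=\omega_1$. If $N<m^2$, it follows that $\omega_*>n$: this is clear for $n\le0$, and for $n>0$ we take $s=n\ne\omega_1$. So $\nu\ge n$ in both cases.

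\begin{lemma}\label{lem:first}
The function $b$ is decreasing on $(0,r_0]$, and $a(r_0)<0$.
\end{lemma}

\begin{proof}
Let $X=b-(n+1)a$. It is positive near $r=0$, since $m'>1$. By \eqref{eq:ab},
\[
(W^{m'}X)^{\textstyle\cdot}=-(n+1)W^{m'}\dot a\ge0\quad\text{on }(0,r_0].
\]
Hence $X>0$ and $\dot b=-m'\kappa X<0$ there. At $r_0$ we have $b=na$, so $a(r_0)=-X(r_0)<0$.
\end{proof}

\begin{lemma}\label{lem:key}
We have $\omega(r_0)\ge\nu$.
\end{lemma}

\begin{proof}
Let $P_0(r)=\int_0^r\rho^{N-1}y\,\Gamma(u)\dd\rho$. We first check that $P_0\ge0$ on $(0,R)$. If $N<m^2$, then $\Gamma\ge0$ by \ref{H3}. If $N\ge m^2$, then $P_0=P$, and $\Gamma$ has the sign of $m^*-1-g$. By \ref{H3}, $P$ is first non-decreasing and then non-increasing, where either phase may be absent. Since $P(0)=0$ and $P(R)=W(R)y(R)>0$, we again get $P_0\ge0$.

From \eqref{eq:Poh},
\begin{equation}\label{eq:dP}
\delta P=Wy(mb-na)-\nu Wu\big((m-1)b-\kappa a\big).
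\end{equation}
By Proposition~\ref{prop:ab}, $\delta P=O(r^N)$ and $aP_0=O(r^N)$ as $r\to0$. In the level variable, \eqref{eq:Pdot} reads $-\mathrm dP/\mathrm dt=(\nu-n)W+r^N\Gamma(t)$. Applying $\delta$ and integrating, we obtain
\[
\delta P(r_0)=\int_0^{r_0}\Big[(\nu-n)(m-1)b\,Wy+Na\,\dot P_0\Big]\frac{\mathrm dr}r .
\]
Write $a_0=a(r_0)<0$. By Lemma~\ref{lem:first}, on $(0,r_0]$ we have
\[
(m-1)b\ge(m-1)na_0=(N-m)a_0\ge Na_0 .
\]
Since $\dot a\le0$ and $P_0\ge0$, integration by parts gives
\[
\int_0^{r_0}a\dot P_0\,\frac{\mathrm dr}r=a_0P_0(r_0)-\int_0^{r_0}\dot aP_0\,\frac{\mathrm dr}r\ge a_0P_0(r_0).
\]
Therefore $\delta P(r_0)\ge Na_0P(r_0)$. On the other hand, inserting $b=na_0$ in \eqref{eq:dP} and using \eqref{eq:Poh}, we find
\[
\delta P-Na_0P=-m\,a_0\,Wu\,(\omega-\nu)\quad\text{at }r_0 .
\]
As $a_0<0$, the lemma follows.
\end{proof}

By Lemma~\ref{lem:key} and Proposition~\ref{prop:omega}, $\omega$ is strictly increasing on $[r_0,R)$. Our second auxiliary function is
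\[
\Phi=ub-ya .
\]
From \eqref{eq:sys} and \eqref{eq:ab} we get $\dot\Phi=m'\kappa u\big((n+1)a-b\big)-\frac\kappa{m-1}ya$. Equivalently,
\begin{equation}\label{eq:Phi}
(W^{m'}\Phi)^{\textstyle\cdot}=\frac{m+1}{m-1}\,\kappa\,W^{m'}u\,a\,(\omega_1-\omega).
\end{equation}
Moreover,
\begin{equation}\label{eq:Phi0}
\Phi(r_0)=|a(r_0)|\,u(r_0)\,\big(\omega(r_0)-n\big).
\end{equation}

Let $r_2\in(r_0,R]$ be maximal with the property that $a<0$ on $[r_0,r_2)$.

\smallskip
\noindent\textbf{Claim.} $\Phi(r_2)>0$.
\smallskip

The Claim implies \eqref{eq:goal}. Indeed, if $a(r_2)=0$, then $u(r_2)b(r_2)>0$, and so $\dot a(r_2)=-b(r_2)<0$. This is impossible, because $a<0$ to the left of $r_2$. Hence $a(r_2)<0$ and $r_2=R$.

\subsection{Proof of the Claim for $N\ge m^2$}
By Lemma~\ref{lem:key} and \eqref{eq:dim}, we have $\omega(r_0)\ge n\ge\omega_1$. So $\Phi(r_0)\ge0$ by \eqref{eq:Phi0}. On $(r_0,r_2)$ we have $\omega>\omega_1$ and $a<0$, and \eqref{eq:Phi} shows that $W^{m'}\Phi$ is strictly increasing. Thus $\Phi(r_2)>0$.\qed

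\subsection{Proof of the Claim for $N<m^2$}
Now $\omega(r_0)\ge\omega_*>n$, so $\Phi(r_0)>0$. Suppose that $\Phi$ has a first zero $r_3\in(r_0,r_2]$.

If $\omega>\omega_1$ somewhere in $(r_0,r_3)$, then by \eqref{eq:Phi} the function $W^{m'}\Phi$ is positive and increasing just to the left of $r_3$, which is absurd. Hence $r_3<R$ and $\omega\le\omega_1$ on $[r_0,r_3]$. Also $a(r_3)\ne0$, since otherwise $a$ and $b$ would both vanish at $r_3$, and hence identically by \eqref{eq:ab}.

So $\theta=b/a$ is defined on $[r_0,r_3]$. It satisfies
\[
\dot\theta=m'\kappa(n+1-\theta)+\theta(\theta-n),\qquad \theta(r_0)=n .
\]
Since $\dot\theta>0$ wherever $\theta=n$, and since $\Phi=ua(\theta-\omega)$, we have
\begin{equation}\label{eq:order}
n<\theta<\omega\le\omega_1\quad\text{on }(r_0,r_3),\qquad \theta(r_3)=\omega(r_3).
\end{equation}
Consider $E=\omega^m(n+1-\theta)$. In its derivative the terms containing $\kappa$ cancel:
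\[
\dot E=\omega^m\big[m(n+1-\theta)(\omega-n)-\theta(\theta-n)\big].
\]
The inequality $\theta<\omega_1$ gives $m(n+1-\theta)>\max\{\theta,0\}$. Together with \eqref{eq:order}, this shows that $\dot E>0$ on $(r_0,r_3)$. By \eqref{eq:max},
\[
\omega_*^m\ge E(r_3)>E(r_0)=\omega(r_0)^m\ge\omega_*^m ,
\]
a contradiction. This proves the Claim, and with it Proposition~\ref{prop:osc}.\qed

\subsection{Proof of Theorem \ref{th:main} and Corollary \ref{cor}}
Under \ref{H1}--\ref{H3}, Propositions~\ref{prop:zero} and~\ref{prop:osc} give $\phi(R(\alpha))<0$ for all $\alpha\in\mathcal C$. Theorem~\ref{th:main} now follows from Proposition~\ref{prop:red}.

We turn to Corollary~\ref{cor}. Let $m=2$ and $L=-\Delta-f'(u)$, so that $L\phi=0$. By Sturm's theorem, the number of non-positive radial Dirichlet eigenvalues of $L$ equals the number of zeros of $\phi$ in $(0,R]$.

The non-radial eigenvalues are positive, by the following standard argument. The function $w=-u'$ is positive on $(0,R]$ and solves $Lw+(N-1)r^{-2}w=0$. Let $\chi(r)>0$ be the first eigenfunction of $L$ in the sector of spherical harmonics of degree $j\ge1$, with eigenvalue $\mu$. Then
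\[
\mu\int_0^R\chi w\,r^{N-1}\dd r=-R^{N-1}\chi'(R)w(R)+(j-1)(j+N-1)\int_0^R\chi w\,r^{N-3}\dd r>0 .
\]
Parts (i) and (ii) therefore follow from Propositions~\ref{prop:zero} and~\ref{prop:osc} and Theorem~\ref{th:main}.

For (iii) we use the classical computation of the direction of a turning point; see \cite{OS}. Since $f$ has a positive lower bound on each interval $[0,\alpha]$, we have $\mathcal C=(0,\infty)$. Moreover $R\in C^2$. Suppose that $R'(\alpha)=0$. Then $\phi(R)=0$, and Proposition~\ref{prop:osc} gives $\phi>0$ on $[0,R)$, so $\phi'(R)<0$. The function $\partial_\alpha^2u$ solves $L\partial^2_\alpha u=f''(u)\phi^2$ and equals $|u'(R)|R''(\alpha)$ at $r=R$. Green's formula yields
\[
R^{N-1}\phi'(R)\,|u'(R)|\,R''(\alpha)=\int_0^Rf''(u)\phi^3r^{N-1}\dd r .
\]
The integral is positive. Otherwise $f$ would be affine on $[0,\alpha]$, so that $uf'-f=-f(0)<0$, in contradiction with \eqref{eq:Z}. Thus every critical point of $R(\alpha)$ is a strict local maximum. There is then at most one critical point, and $R(\alpha)$ takes each value at most twice.\qed

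\section{Proof of Theorem \ref{th:sharp}}

From now on $N>m$, and $P$ and $\Gamma$ are given by \eqref{eq:Poh} and \eqref{eq:Pdot} with $\nu=n$. We begin with a comparison with the solutions of the critical equation, of the kind used in \cite{AP,KP}.

\begin{lemma}\label{lem:bubble}
Assume \ref{H1} and $g\le m^*-1$. Then, on $(0,R)$,
\begin{gather}
\omega-n+\frac nN\kappa\ge0,\label{eq:Ppos}\\
u\le\alpha\big(1+c_\alpha r^{m'}\big)^{-n/m'},\qquad c_\alpha=\frac1{n\alpha}\Big(\frac{f(\alpha)}N\Big)^{1/(m-1)}.\label{eq:bubble}
\end{gather}
If $f=c_1u^q+c_2u^p$ with $c_1>0$, $c_2\ge0$ and $N/n<q+1<p+1\le m^*$, then $\mathcal C=(0,\infty)$.
\end{lemma}

\begin{proof}
Since $\Gamma\ge0$, we have $P\ge0$, which is \eqref{eq:Ppos}. With $\gamma=m'/n=m/(N-m)$, it follows from \eqref{eq:sys} that $\dot\omega\ge\gamma\omega(n-\omega)$. Let $v=(\alpha/u)^\gamma$, so that $\dot v=\gamma\omega v$. Then $v(n-\omega)$ is non-increasing, and hence at most $n$. This means that $\dot v\ge m'(v-1)$. So $r^{-m'}(v-1)$ is non-decreasing, and its limit at $r=0$ is $c_\alpha$. This proves \eqref{eq:bubble}.

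For the last assertion, suppose that $R=\infty$. Then $\omega<n$ by Proposition~\ref{prop:omega}, and so
\[
P\le\frac nNr^Nuf(u)=O\big(r^{N-(q+1)n}\big)\to0\quad\text{as }r\to\infty .
\]
But $\Gamma>0$, so $P$ is positive and increasing, a contradiction.
\end{proof}

Now let $f$ be as in Theorem~\ref{th:sharp}. The hypothesis on $q$ reads $N/n<q+1<m'(N-n)/n$. Since $N<m^2$ is equivalent to $N>mn$, this range is non-empty, and $q+1>m$. By Lemma~\ref{lem:bubble}, $R(\alpha)$ is finite and continuous on $(0,\infty)$. It is enough to show that it tends to infinity at both ends. Below, $c$ and $C$ are positive constants independent of $\alpha$.

As $f$ is increasing, $W\le f(\alpha)r^N/N$, and therefore
\begin{equation}\label{eq:drop}
\alpha-u(r)\le Cf(\alpha)^{1/(m-1)}r^{m'} .
\end{equation}
Taking $r=R$ and using $q>m-1$, we see that $R(\alpha)\to\infty$ as $\alpha\to0$.

Next let $\alpha\ge1$. Here $\Gamma(t)=\frac nN(p-q)t^q$. Integrating \eqref{eq:Pdot} over $(0,R)$, and then integrating by parts, we obtain
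\begin{equation}\label{eq:PohR}
R^{-n}W(R)^{m'}=\frac{n(p-q)}{q+1}\int_0^Ru^{q+1}r^{N-1}\dd r .
\end{equation}
Set $\ell=\alpha^{-m/(N-m)}$, so that $\ell^N=\alpha^{-p-1}$. Then $c_\alpha\ge c\,\ell^{-m'}$. By \eqref{eq:bubble} and $(q+1)n>N$, the right side of \eqref{eq:PohR} is at most $C\alpha^{q+1}\ell^N=C\alpha^{q-p}$. By \eqref{eq:drop}, $u\ge\alpha/2$ on $[0,c\ell]$, whence $W(R)\ge c\,\alpha^p\ell^N=c/\alpha$. Consequently,
\[
R(\alpha)^n\ge c\,\alpha^{p-q-m'}\to\infty\quad\text{as }\alpha\to\infty .
\]
This completes the proof.\qed

\section{Proof of Theorem \ref{th:two}}

If $N\ge4$, or if $N=3$ and $p\le9/2$, part (i) is contained in Corollary~\ref{cor}, because $g\le p$. So we assume that $N=3$, $m=2$ and $n=1$, and that
\begin{equation}\label{eq:range}
\sigma:=5-p\in[0,\tfrac12],\qquad d:=p-q\in(0,2].
\end{equation}
In particular, $q\ge5/2$.

\subsection{Reduction to a degenerate solution}
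By scaling, a solution of \eqref{eq:ivp} for $\lambda u^q+u^p$ becomes the solution of height $1$ for
\[
f(u)=u^q+\varepsilon u^p,\qquad \varepsilon=\alpha^{p-q}/\lambda ,
\]
and $\phi$ undergoes the same dilation. We keep this normalization until the proof of (i) is finished. By Lemma~\ref{lem:bubble}, $R<\infty$ for all $\varepsilon\ge0$. By \eqref{eq:sys} and \eqref{eq:Ppos}, $\dot\omega\ge\frac23\kappa\omega>0$. Thus $\omega$ increases from $0$ to $\infty$ on $(0,R)$. With $L=-\Delta-f'(u)$ we have
\begin{equation}\label{eq:L}
L\phi=0,\qquad Lu=f-uf',\qquad Ly=-2f .
\end{equation}

We shall prove that for every $\varepsilon\ge0$,
\begin{equation}\label{eq:good}
\phi\text{ has exactly one zero in }(0,R),\text{ and }\phi(R)<0 .
\end{equation}
Part (i) then follows from Proposition~\ref{prop:red} and the spectral argument in the proof of Corollary~\ref{cor}.

For $\varepsilon=0$ we have $\phi=u-\frac{q-1}2y=u\big(1-\frac{q-1}2\omega\big)$, and \eqref{eq:good} holds. The zeros of $\phi$ are simple, and $\phi$ and $R$ depend continuously on $\varepsilon$. So, if \eqref{eq:good} fails, it fails for a smallest $\varepsilon>0$. For this value, $\phi$ has at most one zero in $(0,R)$, and at least one by Proposition~\ref{prop:zero}. Hence
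\begin{equation}\label{eq:deg}
\phi\text{ has exactly one zero in }(0,R),\text{ and }\phi(R)=0 .
\end{equation}
We assume \eqref{eq:deg} and look for a contradiction. Let $\psi$ be the positive multiple of $\phi$ with $\psi'(R)=-u'(R)$, and put $h=\psi/u$. Then $h$ is continuous on $[0,R]$.

\subsection{Convexity and moments}

\begin{lemma}\label{lem:convex}
The function $h$ is a strictly decreasing convex function of $\omega$.
\end{lemma}

\begin{proof}
Let $Z_1=-r^2u^2h'$ and $Y=r^2u^2\omega'>0$. Writing $g$ for $g(u(r))$, we get from \eqref{eq:L}
\begin{equation}\label{eq:ZY}
Z_1'=r^2uf\,(g-1)h,\qquad Y'=r^2uf\,\big(2-(g-1)\omega\big).
\end{equation}
By \eqref{eq:deg}, $Z_1$ vanishes at $0$ and at $R$, and it first increases and then decreases. So $Z_1>0$ on $(0,R)$, and $c:=Z_1/Y=-\mathrm dh/\mathrm d\omega$ is positive. Put
\[
V=Yh+Z_1\omega-\frac{2Z_1}{g-1}.
\]
By \eqref{eq:ZY}, we have $Y^2c'=r^2uf\,(g-1)V$. Since $Yh'+Z_1\omega'=0$, \eqref{eq:ZY} also gives
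\[
V'=-2Z_1\frac{\mathrm d}{\mathrm dr}\Big(\frac1{g-1}\Big).
\]
The order function of $u^q+\varepsilon u^p$ is increasing in $u$, and hence decreasing in $r$. So $V'<0$. As $V\to0$ at $r=0$, we conclude that $V<0$ and $c'<0$.
\end{proof}

For $k\ge1$, define
\[
M_k=\int_0^Ru^kr^2\dd r,\qquad H_k=\frac1{M_k}\int_0^Rh\,u^kr^2\dd r,\qquad \Lambda_k=kH_k .
\]
Since $0<u<1$ on $(0,R)$, the function $k\mapsto M_k$ is strictly decreasing and strictly log-convex. Integration by parts gives
\begin{equation}\label{eq:mean}
k\int_0^R\omega\,u^kr^2\dd r=3M_k .
\end{equation}
The next lemma is proved by counting sign changes, as in the theory of total positivity \cite{Ka}.

\begin{lemma}\label{lem:moments}
\begin{itemize}
\item[(i)] $H_k$ is strictly increasing in $k$.
\item[(ii)] $\Lambda_k$ is a convex function of $k$.
\item[(iii)] $H_k$ is a concave function of $1/M_k$.
\end{itemize}
\end{lemma}

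\begin{proof}
(i) The derivative of $H_k$ is the covariance of $h$ and $\log u$ with respect to the probability measure $u^kr^2\dd r/M_k$. It is positive, because both functions are strictly decreasing in $r$.

(ii) Let $k_1<k_2<k_3$, with $k_2=(1-s)k_1+sk_3$, and set
\[
\Psi=(1-s)\frac{k_1u^{k_1}}{M_{k_1}}-\frac{k_2u^{k_2}}{M_{k_2}}+s\frac{k_3u^{k_3}}{M_{k_3}} .
\]
By \eqref{eq:mean}, $\Psi$ is orthogonal to $1$ and to $\omega$ with respect to $r^2\dd r$. The quotient $\Psi/u^{k_2}$ is a strictly convex function of $\log u$, and it is positive near $R$. So $\{\Psi<0\}$ is a non-empty interval with endpoints in $[0,R)$. Let $h_0$ be the affine function of $\omega$ that agrees with $h$ at these endpoints. By Lemma~\ref{lem:convex}, $(h-h_0)\Psi\ge0$. Hence
\[
(1-s)\Lambda_{k_1}-\Lambda_{k_2}+s\Lambda_{k_3}=\int_0^R(h-h_0)\Psi\,r^2\dd r\ge0 .
\]

(iii) This time choose $s\in(0,1)$ so that $1/M_{k_2}=(1-s)/M_{k_1}+s/M_{k_3}$, and set
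\[
\Psi=\frac{u^{k_2}}{M_{k_2}}-(1-s)\frac{u^{k_1}}{M_{k_1}}-s\frac{u^{k_3}}{M_{k_3}} .
\]
Then $\int_0^R\Psi r^2\dd r=0$, and $\Psi=0$ at $r=0$, where $u=1$. The quotient $\Psi/u^{k_2}$ is strictly concave in $\log u$. So there is $\bar r$ such that $\Psi>0$ on $(0,\bar r)$ and $\Psi<0$ on $(\bar r,R)$. Since $h$ is decreasing,
\[
H_{k_2}-(1-s)H_{k_1}-sH_{k_3}=\int_0^R\big(h-h(\bar r)\big)\Psi\,r^2\dd r\ge0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ratio}
With $\eta=(2-\sigma)/12$, we have
\[
\frac{1/M_{q+1}-1/M_q}{1/M_{q+3}-1/M_{q+1}}\ge\eta .
\]
\end{lemma}

\begin{proof}
Let $J=\kappa-3+\frac{3p}5\omega$. From $\dot\kappa=\kappa(3-\kappa-g\omega)$, $g\le p$, \eqref{eq:sys} and \eqref{eq:Ppos}, we get
\[
\dot J+\kappa J\ge\frac{p\,\omega}5(\kappa+3\omega-3)\ge0 .
\]
So $WJ$ is non-decreasing. It vanishes at $r=0$, and therefore $J\ge0$. In other words,
\[
\dot\omega\ge\omega(2-\beta\omega),\qquad \beta:=\tfrac{3p}5-1=2-\tfrac35\sigma .
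\]
It follows that $u^{-\beta}(2-\beta\omega)$ is non-increasing, and hence $\beta\omega\ge2(1-u^\beta)$. Insert this in \eqref{eq:mean} with $k=q+1$. Since $q+1\ge4-\sigma\ge2\beta$, we obtain
\[
M_{q+1+\beta}\ge\Big(1-\frac{3\beta}{2(q+1)}\Big)M_{q+1}\ge\frac14M_{q+1}.
\]
Put $\tau=(M_{q+1}/M_{q+3})^{1/2}>1$. Log-convexity and $\beta\le2$ give
\[
\tau\le4^{1/\beta},\qquad M_q/M_{q+1}\ge\tau .
\]
The quotient in the statement is thus at least
\[
\frac{1-1/\tau}{\tau^2-1}=\frac1{\tau^2+\tau}.
\]
The function $4^{2/\beta}+4^{1/\beta}$ is convex in $\sigma\in[0,\frac12]$. It equals $6$ at $\sigma=0$. At $\sigma=\frac12$ it is less than $\frac{15}2$, because $4^{10/17}<2.27$. Hence $\tau^2+\tau\le6+3\sigma\le12/(2-\sigma)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:two}(i) for $N=3$}

\textbf{Step 1.} \emph{Three identities.} Recall that $\psi(R)=0$ and $\psi'(R)=-u'(R)$. Integrate $L\psi=0$ against $u$, $1$ and $y$, and use \eqref{eq:L}. This gives
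\[
\int_0^R(uf'-f)\psi\,r^2\dd r=0,\qquad \int_0^Rf'\psi\,r^2\dd r=R^2u'(R)=-\int_0^Rf\,r^2\dd r,
\]
and
\[
\int_0^Rf\psi\,r^2\dd r=-\frac12R^3u'(R)^2 .
\]
By \eqref{eq:Pdot}, $R^3u'(R)^2=P(R)=\frac13\int_0^R(5f-uf')y\,r^2\dd r$. Combining this with the first and third identities, we find
\[
\int_0^R(5f-uf')\big(\psi+\tfrac23y\big)r^2\dd r=0 .
\]
Set $A=-\Lambda_{q+1}$ and $B=\Lambda_{p+1}$. In view of \eqref{eq:mean}, we have shown that
\begin{align}
\frac{q-1}{q+1}M_{q+1}A&=\frac{p-1}{p+1}\,\varepsilon M_{p+1}B,\label{eq:I}\\
M_q(-\Lambda_q-1)&=\varepsilon M_p(\Lambda_p+1),\label{eq:II}\\
\frac{5-q}{q+1}M_{q+1}(A-2)&=\frac\sigma{p+1}\,\varepsilon M_{p+1}(B+2).\label{eq:III}
\end{align}
By \eqref{eq:I}, $A$ and $B$ have the same sign. Since $H_{q+1}<H_{p+1}$, both are positive. Dividing \eqref{eq:III} by \eqref{eq:I}, we get
\begin{equation}\label{eq:A}
1-\frac2A\ge\frac{\sigma(q-1)}{(5-q)(p-1)}\ge0 .
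\end{equation}

\textbf{Step 2.} \emph{A lower bound for $\Lambda_p+1$.} Since $d\le2$, we have $H_{q+3}\ge H_{p+1}>0$. Lemma~\ref{lem:moments}(iii) and Lemma~\ref{lem:ratio} then give
\[
H_{q+1}-H_q\ge\eta\,(H_{q+3}-H_{q+1})\ge-\eta H_{q+1}.
\]
Hence
\begin{equation}\label{eq:Lq}
-\Lambda_q\ge(1+\eta)\frac q{q+1}A>1 .
\end{equation}
Strict log-convexity gives $M_q/M_p>M_{q+1}/M_{p+1}$. So \eqref{eq:II} and \eqref{eq:I} imply
\begin{equation}\label{eq:low}
\Lambda_p+1>\frac{(p-1)(q+1)}{(p+1)(q-1)}\cdot\frac BA\,(-\Lambda_q-1)>0 .
\end{equation}

\textbf{Step 3.} \emph{An upper bound for $\Lambda_p+1$.} If $d\le1$, then $p\le q+1$, and Lemma~\ref{lem:moments}(i) yields $\Lambda_p\le-\frac p{q+1}A<-1$. This contradicts \eqref{eq:low}. So $1<d\le2$. Since
\[
p=\frac1d(q+1)+\frac{d-1}d(p+1)
\]
and $A\ge2\ge d$, Lemma~\ref{lem:moments}(ii) gives
\begin{equation}\label{eq:up}
\Lambda_p+1\le1-\frac Ad+\frac{d-1}dB\le\frac{d-1}dB .
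\end{equation}

\textbf{Step 4.} \emph{Conclusion.} From \eqref{eq:A}--\eqref{eq:up} we obtain
\begin{equation}\label{eq:final}
\begin{aligned}
\frac{2(d-1)}d\cdot\frac{p+1}{p-1}&>\frac{2(1+\eta)q}{q-1}-\frac{q+1}{q-1}\cdot\frac2A\\
&\ge1+\frac{2\eta q}{q-1}+\frac{\sigma(q+1)}{(5-q)(p-1)} .
\end{aligned}
\end{equation}
By \eqref{eq:range},
\[
\frac{2(d-1)}d\le\frac d2,\qquad \frac{p+1}{p-1}=1+\frac2{4-\sigma}\le\frac32+\frac\sigma7 .
\]
So the left side of \eqref{eq:final} is at most $\frac d2\big(\frac32+\frac\sigma7\big)$. Again by \eqref{eq:range},
\[
\frac{2q}{q-1}\ge2+\frac2{4-d}\ge\frac{3d}2,\qquad q+1\ge p-1,\qquad 5-q\le\frac52,\qquad 1\ge\frac d2 .
\]
So the right side of \eqref{eq:final} is at least
\[
\frac d2\Big(1+3\eta+\frac{2\sigma}5\Big)=\frac d2\Big(\frac32+\frac{3\sigma}{20}\Big).
\]
As $\frac3{20}>\frac17$, this is a contradiction. Thus \eqref{eq:good} holds, and part (i) is proved.\qed

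\subsection{Proof of Theorem \ref{th:two}(ii)}
The substitution $u(x)=\sqrt\lambda\,w(\lambda x)$ turns \eqref{eq:two} into the problem for $f(w)=w^3+w^5$ in $B_{\lambda R}$. For this $f$, Lemma~\ref{lem:bubble} and the proof of (i) show that $R(\alpha)$ is finite, continuous and strictly decreasing on $(0,\infty)$. By \eqref{eq:drop}, it tends to $\infty$ as $\alpha\to0$. Its range is therefore the open half-line $(R_\infty,\infty)$, where $R_\infty=\lim_{\alpha\to\infty}R(\alpha)$.

It remains to compute this limit; compare \cite{AP}. Let $w$ be the solution of height $\alpha$. Formula \eqref{eq:PohR} reads
\[
R(\alpha)=2\Big(\int_0^R(w^3+w^5)r^2\dd r\Big)^2\Big/\int_0^Rw^4r^2\dd r .
\]
As $\alpha\to\infty$, the functions $\alpha^{-1}w(\alpha^{-2}\rho)$ converge locally uniformly to
\[
U(\rho)=(1+\rho^2/3)^{-1/2},
\]
and they lie below $U$ by \eqref{eq:bubble}. Dominated convergence gives
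\[
\alpha\int_0^Rw^5r^2\dd r\to\int_0^\infty U^5\rho^2\dd\rho=\sqrt3,\qquad
\alpha^2\int_0^Rw^4r^2\dd r\to\int_0^\infty U^4\rho^2\dd\rho=\frac{3\sqrt3\,\pi}4 .
\]
Since $R(\alpha)$ stays bounded, $\int_0^Rw^3r^2\dd r=O(\alpha^{-3}\log\alpha)$. Hence $R_\infty=8/(\sqrt3\,\pi)$, as asserted.\qed

\end{document}
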